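\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{lemma}{section}
\numberwithin{claim}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{Asymptotic stability of solitons of the gKdV equations\\ among waves of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the generalized Korteweg--de Vries equation
$$\partial_t u+\partial_x(\partial_x^2u+f(u))=0$$
when $f$ is positive away from the origin, as in the quartic case $f(u)=u^4$. We prove that a bounded $H^1$ solution which stays close to solitons on a moving window of fixed length converges locally to the soliton family. No smallness is required outside the window, where the solution may contain other solitons, breathers or large radiation. The tolerance does not depend on the mass or the energy. The statement is false for $f(u)=u^3$.

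It follows that a soliton is never bound to another wave, and that resolution into solitons up to a fixed error in $L^\infty$ implies exact resolution in $H^1$ in the soliton region. The proof rests on a virial estimate in which the action of all distant waves on the soliton has a sign. The soliton resolution conjecture itself is not proved here.
\end{abstract}

\section{Introduction}

This paper concerns large solutions of the generalized Korteweg--de Vries (gKdV) equations
\begin{equation}\label{kdv}
\partial_t u+\partial_x(\partial_x^2u+f(u))=0,\qquad x\in\R .
\end{equation}
We fix $f\in C^\infty(\R)$ and $K>0$ such that, for some $a>0$ and some integer $p\ge2$,
\begin{equation}\label{hypf}
f(s)=as^p+O(s^{p+1})\ \text{ as } s\to0,\qquad f(s)>0\ \text{ for } 0<|s|\le K .
\end{equation}
In particular, $p$ is even. The powers $u^2,u^4,u^6,\dots$ are admissible with any $K$, and so are $u^2+u^3$ and $u^4-u^6$ with $K<1$. Set $F(s)=\int_0^sf$.

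By a solution we mean an $H^1$ solution in the sense of Kenig, Ponce and Vega \cite{KPV89,KPV}; see \cite[Remark 3]{MM} for general $f$. On a compact time interval, such a solution is a limit in $C_tH^1$ of $H^\infty$ solutions. It conserves
$$M(u)=\int u^2,\qquad E(u)=\frac12\int u_x^2-\int F(u),$$
so that it is bounded in $H^1$ if $|u|\le K$.

The solitons are the solutions $Q_c(x-x_0-ct)$, where $Q_c\in H^1(\R)$ is even, positive, and solves $Q_c''+f(Q_c)=cQ_c$. As in \cite{MM}, let $c_*\in(0,+\infty]$ be the largest number such that $Q_c$ exists for all $c\in(0,c_*)$. For a power, $c_*=+\infty$. We fix a compact interval $\cI\subset(0,c_*)$, of any length.

We say that $u$ \emph{has an $(\alpha,R)$-crest} on a time interval $J$ if there is a continuous function $r:J\to\R$ such that
\begin{equation}\label{crest}
\forall t\in J,\qquad \min_{c\in\cI}\ \sup_{|x|\le R}|u(t,x+r(t))-Q_c(x)|\le\alpha .
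\end{equation}
This condition says nothing about $u$ in the region $|x-r(t)|>R$. Our main result is as follows.

\begin{theorem}[Asymptotic stability under a local assumption]\label{TH1}
Assume \eqref{hypf}. There exist $\alpha,R,C>0$, depending only on $f$, $K$ and $\cI$, with the following property. Let $u$ be a solution of \eqref{kdv} on $[0,+\infty)$ with $|u|\le K$ which has an $(\alpha,R)$-crest. Then there are $C^1$ functions $c(t)\in(0,c_*)$ and $\rho(t)$, with $|\rho-r|\le1$, such that
$$\eta(t,x)=u(t,x+\rho(t))-Q_{c(t)}(x)$$
satisfies:
\begin{enumerate}
\item Integrated decay.
\begin{equation}\label{main}
\int_0^{\infty}\!\!\int\Big((\eta_{xx}^2+\eta_x^2+\eta^2)e^{-\frac32\sqrt{c(t)}|x|}+|\eta|^pe^{-\sqrt{c(t)}|x|}\Big)dx\,dt\le C\sup_{t\ge0}\|\eta(t)\|_{H^1}^2<+\infty .
\end{equation}
\item Local convergence. As $t\to+\infty$, $\eta(t)\to0$ in $H^1_{\rm loc}(\R)$ and $|\dot c|+|\dot\rho-c|\to0$.
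\item Convergence of the speed. $M(Q_{c(t)})$ and $E(Q_{c(t)})$ have limits as $t\to+\infty$. If $c\mapsto M(Q_c)$ is constant on no interval, then $c(t)$ has a limit.
\end{enumerate}
\end{theorem}

The same estimate gives a rigidity theorem for solutions of any size.

\begin{theorem}[Liouville property]\label{TH2}
Assume \eqref{hypf} and let $\alpha,R$ be as in Theorem \ref{TH1}. Let $u$ be a solution of \eqref{kdv} on $\R$ with $|u|\le K$ which has an $(\alpha,R)$-crest. If $\{u(t,\cdot+r(t)):t\in\R\}$ is precompact in $H^1$, then $u$ is a soliton.
\end{theorem}

Thus a breather of the quartic equation, if there is one, cannot contain a single hump that stays close to a soliton, however many other humps it has. In Section 5 we deduce from Theorem \ref{TH1} a criterion for soliton resolution (Theorem \ref{TH3}). A solution which stays within a fixed $L^\infty$ distance of a sum of separated solitons on $x>\beta t$ converges to such a sum in $H^1(x>\beta't)$, for every $\beta'>\beta$. The distance allowed is independent of the number of solitons and of the mass of the remainder, and the speeds need not be distinct or ordered.

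\smallskip

The asymptotic stability of gKdV solitons was first proved by Pego and Weinstein \cite{PW}, for exponentially localized perturbations. Martel and Merle treated the energy space, first for powers \cite{MM01,MM05} and then for general $f$ in \cite{MM}. The latter paper is our starting point. Its Theorems 1 and 2 give convergence and rigidity when $u(t)$ stays close to one soliton in $H^1(\R)$. Sums of solitons were studied in \cite{MMT,Fr}. For $f(u)=u^4$, Tao \cite{Tao4} and Koch and Marzuola \cite{KM} obtained scattering of the remainder when it is small in critical spaces. For $f(u)=u^5$, the recent papers \cite{ZLL,SR} describe the solutions whose mass is below or near that of the soliton. In all these works, either the remainder is small in a norm on the whole line, or the total mass is restricted.

No such smallness is available in the soliton resolution problem. A soliton may travel next to another large wave with the same mean speed, and exchange mass and energy with it through tails and radiation. The usual monotonicity formulas do not separate the two waves, since no line in the $(t,x)$ plane moves away from both. Theorem \ref{TH1} shows that such a coupling cannot last when $f$ is positive, whatever the other wave is. The repulsion of two solitons of the same sign was known, through an explicit computation of their interaction \cite{Mi,Ng}. Here no description of the second wave is needed.

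\smallskip

The proof uses the functional
$$\cJ=\int\psi\,\Big(\eta_x^2-2\big[F(Q_c+\eta)-F(Q_c)-f(Q_c)\eta\big]+\kappa\eta^2\Big),$$
where $\psi$ is odd, increasing and bounded, and $0<\kappa<c$. The idea of playing the motion of energy against that of mass comes from Tao's monotonicity formula for the defocusing equation \cite{Tao2}. The derivative of $\cJ$ contains the term
$$2(\dot\rho-\kappa)\int\psi\,Q_c'\,\big[f(Q_c+\eta)-f(Q_c)-f'(Q_c)\eta\big].$$
We have $\psi Q_c'\le0$, and far from the soliton the bracket is bounded below by a multiple of $|\eta|^p$, even when $\eta$ is large. So this term is negative, for the waves ahead of the soliton as well as for those behind it. We choose $\psi'$ to decay faster than $Q_c$ and more slowly than $Q_c^2$. The first condition lets this term absorb all the other contributions of distant waves. The second one keeps the Kato smoothing terms coercive, as in \cite{PW}. What remains is an error localized on the soliton, which we control with the dual virial identity of \cite{MM}. Closing a large scale virial estimate by a second, local estimate is a scheme due to Kowalczyk, Martel and Mu\~noz \cite{KMM}.

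\medskip

\noindent\emph{Remark 1.}\quad A sign condition is necessary. For $f(u)=u^3$ there are explicit solutions made of a soliton and a breather with the same speed, at an arbitrarily large distance from each other \cite{Wa}. They are periodic in time in the moving frame, and they violate the conclusions of both theorems. Finite mass is also necessary, as periodic traveling waves of large period show.

\medskip

\noindent\emph{Remark 2.}\quad The term $|\eta|^p$ in \eqref{main} measures the repulsion. Let $d_\varepsilon(t)$ be the distance from the origin to the set $\{|\eta(t)|\ge\varepsilon\}$. Since $\eta$ is bounded in $H^1$, \eqref{main} gives $\int_0^\infty e^{-\sqrt{c(t)}\,d_\varepsilon(t)}dt<+\infty$ for every $\varepsilon>0$.

\medskip

\noindent\emph{Remark 3.}\quad For $f(u)=u^4$, every solution is global and bounded, and $M(Q_c)$ is strictly increasing. In that case \eqref{crest} is the only assumption of Theorem \ref{TH1}, and $c(t)$ converges. For $u^6,u^8,\dots$ the solitons are unstable, but this plays no role.

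\medskip

\noindent\emph{Remark 4.}\quad These results fall short of the soliton resolution conjecture. Like the hypothesis of \cite{MM}, condition \eqref{crest} is imposed for all time. It cannot follow from a local condition at $t=0$, because a faster soliton may come from behind. We do not prove that an arbitrary solution eventually satisfies it, and we do not exclude breathers that have no permanent soliton-like hump.

\medskip

Section 2 collects facts about solitons and sets up the decomposition. Section 3 contains the main estimate and the proof of Theorem \ref{TH2}. Theorem \ref{TH1} is proved in Section 4, and several solitons are considered in Section 5.

\section{Preliminary results}

Fix a compact interval $\cI'\subset(0,c_*)$ that contains $\cI$ in its interior. Unless otherwise stated, the positive constants $C$ and $\lambda$ depend only on $f$, $K$ and $\cI$. For $c\in\cI'$ we write
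$$Q=Q_c,\qquad S=S_c=\partial_cQ_c,\qquad y=\sqrt c\,x .$$

\subsection{Stationary equation and linearized operator}

The following facts are in \cite[Section 2]{MM} or follow from the first integral $(Q')^2=cQ^2-2F(Q)$. The profile $Q$ is smooth in $(c,x)$, and $xQ'(x)<0$ for $x\ne0$. Uniformly for $c\in\cI'$,
\begin{equation}\label{decay}
\begin{gathered}
Q+|Q'|+|Q''|\le Ce^{-|y|},\qquad |S|+|S'|\le C(1+|y|)e^{-|y|},\\
|Q'|\ge C^{-1}e^{-|y|}\quad\text{for }|x|\ge1 .
\end{gathered}
\end{equation}
Moreover $f(Q(0))>cQ(0)$. Differentiating $cQ(0)^2=2F(Q(0))$ in $c$, we see that $S(0)>0$. The operator $\cL=\cL_c=-\partial_x^2+c-f'(Q)$ satisfies
\begin{equation}\label{kernel}
\ker\cL=\operatorname{span}Q',\qquad \cL S=-Q .
\end{equation}

Let $\mu=-Q'/Q$. This function is bounded, with all its derivatives. By \cite[Claim 2.2 and Lemma 3.2]{MM}, the condition $c<c_*$ gives $\mu'>0$ on $\R$, and for all complex valued $v\in H^2(\R)$,
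\begin{equation}\label{dual}
-\operatorname{Re}\int v'\,\cL(\mu\bar v)=\frac32\int\mu'\,|v'+\mu v|^2 .
\end{equation}
One checks \eqref{dual} by integrating by parts and using $\mu''+(f'(Q)-c)\mu=3\mu\mu'-\mu^3$, which is the equation $\cL Q'=0$.

\subsection{The nonlinear remainder}

Set
$$g=f(Q+\eta)-f(Q),\qquad G=F(Q+\eta)-F(Q)-f(Q)\eta,\qquad N=g-f'(Q)\eta .$$
When $|Q+\eta|\le K$, the bounds $|f'(s)|\le C|s|^{p-1}$ and $|f''(s)|\le C|s|^{p-2}$ give
\begin{equation}\label{gbounds}
\begin{gathered}
|g|+|N|\le C|\eta|,\qquad |G|+|N|\le C\eta^2,\\
g^2+|G|\le C\big(e^{-|y|}\eta^2+|\eta|^{p+1}\big),\qquad |N|\le C\big(Q^{p-2}\eta^2+|\eta|^p\big).
\end{gathered}
\end{equation}
The positivity of $f$ is used only in the next claim.

\begin{claim}\label{sign}
There exists $B_0\ge1$ such that $N\ge C^{-1}|\eta|^p$ whenever $c\in\cI'$, $|x|\ge B_0$ and $|Q(x)+\eta|\le K$.
\end{claim}

\noindent\emph{Proof.} Choose $s_0\in(0,K)$ such that $f''(s)\ge\frac a2|s|^{p-2}$ for $|s|\le s_0$. If $Q\le s_0$ and $|Q+\eta|\le s_0$, then
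$$N\ge\frac a2\,\eta^2\int_0^1(1-\theta)|Q+\theta\eta|^{p-2}d\theta\ge C^{-1}|\eta|^p,$$
because $\inf_{z\in\R}\int_0^1(1-\theta)|z+\theta|^{p-2}d\theta>0$. If $s_0\le|Q+\eta|\le K$, then $N=f(Q+\eta)+O(Q)$. By \eqref{hypf}, this is bounded below by a positive constant when $|x|$ is large. \hfill$\square$

\subsection{Decomposition of a solution near a crest}

Fix an even function $\chi\in C_c^\infty(-1,1)$, with $\chi\ge0$ and $\chi\not\equiv0$, whose support is so small that $S_c>0$ on it for all $c\in\cI'$. Then
\begin{equation}\label{nondeg}
\int x\chi\,Q'<0,\qquad \int\chi\,S>0,\qquad \int x\chi\,S=\int\chi\,Q'=0 .
\end{equation}

\begin{lemma}[Modulation]\label{modul}
Let $R\ge3$ and let $\alpha$ be small. If $u$ is a solution with $|u|\le K$ which has an $(\alpha,R)$-crest on $J$, there are $C^1$ functions $c:J\to\cI'$ and $\rho:J\to\R$ such that $\eta(t,x)=u(t,x+\rho(t))-Q_{c(t)}(x)$ satisfies
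\begin{gather}
\int\chi\,\eta=\int x\chi\,\eta=0,\label{ortho}\\
|\rho-r|+\operatorname{dist}(c,\cI)+\sup_{|x|\le R-1}|\eta|\le C\alpha,\label{small}\\
|\dot c|+|\dot\rho-c|\le C\|\eta\|_{L^2(-1,1)}\le C\alpha .\label{param}
\end{gather}
Moreover, with $m=(\dot\rho-c)Q'-\dot c\,S$,
\begin{equation}\label{eqeta}
\partial_t\eta=-(\eta_{xx}+g)_x+\dot\rho\,\eta_x+m=(\cL\eta-N)_x+(\dot\rho-c)\eta_x+m .
\end{equation}
\end{lemma}

\noindent\emph{Proof.} Let $c_0\in\cI$ achieve the minimum in \eqref{crest} at time $t$. Since the profiles are even, the second condition in \eqref{ortho} reads $\int x\chi(x)u(t,x+\rho)\,dx=0$. For $|\rho-r|\le1$, the left side is $O(\alpha)$-close in $C^1$ to $\int x\chi(x)Q_{c_0}(x+\rho-r)\,dx$. This function of $\rho$ has a simple zero at $r$. So there is a unique solution $\rho$ in a fixed neighborhood of $r$, and $|\rho-r|\le C\alpha$.

The first condition reads $\int\chi Q_c=\int\chi\,u(t,\cdot+\rho)$. By \eqref{nondeg} it has a unique solution $c\in\cI'$, and $|c-c_0|\le C\alpha$. This gives \eqref{small}. The functions $\rho$ and $c$ are $C^1$, by uniqueness, the continuity of $r$, the implicit function theorem, and the fact that $u\in C^1(J,H^{-2})$.

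Equation \eqref{eqeta} follows from \eqref{kdv} and the equation of $Q$. We pair it with $x\chi$ and with $\chi$, move all derivatives onto these functions, and use \eqref{nondeg} to obtain \eqref{param}. \hfill$\square$

\section{Rigidity results}

We now prove a space-time estimate for $\eta$, from which Theorems \ref{TH1} and \ref{TH2} will follow. We argue with $H^\infty$ solutions. On a compact time interval, the smooth approximations of an $H^1$ solution satisfy our assumptions with $2\alpha$ in place of $\alpha$ and with a slightly larger $K$, for which \eqref{hypf} still holds. Their parameters $c,\rho$ converge uniformly. Hence the time integrated form of \eqref{virial} and the estimate \eqref{spacetime} below extend to $H^1$ solutions, by weak lower semicontinuity of their left sides.

\subsection{Linear estimate}

\begin{lemma}\label{linear}
For all $B\ge1$ and $\delta>0$ there exists $B'\ge B$ with the following property. Let $c\in\cI'$, $\tau\in\R$, $b_1,b_2\in\mathbb C$, and let $\phi\in H^3(-B',B')$ satisfy \eqref{ortho}. Then
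\begin{equation}\label{lin}
\|\phi\|_{H^1(-B,B)}^2\le\delta\|\phi\|_{H^2(-B',B')}^2+B'\,\big\|i\tau\phi-(\cL_c\phi)'-b_1Q_c'+b_2S_c\big\|_{L^2(-B',B')}^2 .
\end{equation}
\end{lemma}

\noindent\emph{Proof.} Suppose that \eqref{lin} fails for $B'=n\to\infty$, with data $c_n,\tau_n,b_{1,n},b_{2,n},\phi_n$ normalized by $\|\phi_n\|_{H^1(-B,B)}=1$. Then $\|\phi_n\|^2_{H^2(-n,n)}\le1/\delta$, and the last norm in \eqref{lin} tends to $0$. Along a subsequence, $c_n\to c$ and $\phi_n\to\phi$ strongly in $H^1_{\rm loc}$, where $\phi\in H^2(\R)$ is nonzero and satisfies \eqref{ortho}.

Pairing with $x\chi$ and $\chi$ removes the term in $\tau_n$ and shows that $b_{1,n}$ and $b_{2,n}$ are bounded. Then $\tau_n\phi_n$ is bounded in $H^{-1}(-B,B)$, so $\tau_n$ is bounded as well. In the limit,
$$i\tau\phi=(\cL\phi)'+b_1Q'-b_2S\quad\text{on }\R ,$$
and therefore $\phi\in H^\infty(\R)$. By \eqref{kernel}, the function $v=\cL\phi$ satisfies
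$$i\tau v=\cL v'+b_2Q,\qquad \int vQ'=0 .$$
Multiply this equation by $\mu\bar v$, integrate, and take the real part. The left side gives $0$, and so does the last term since $\mu Q=-Q'$. By \eqref{dual}, $v'+\mu v=0$, that is, $v$ is a multiple of $Q$. By \eqref{kernel}, $\phi$ is a combination of $S$ and $Q'$. Now \eqref{ortho} and \eqref{nondeg} give $\phi=0$, a contradiction. \hfill$\square$

\begin{lemma}\label{local}
Let $B,\delta,B'$ be as in Lemma \ref{linear}. There exists $\Theta\ge1$ such that, if $R\ge B'+2$, $\alpha$ is small enough, and $u$ is a smooth solution with $|u|\le K$ which has an $(\alpha,R)$-crest on $[t_1,t_2]$, with $t_2-t_1\ge4\Theta$, then
\begin{equation}\label{loc}
\int_{t_1+2\Theta}^{t_2-2\Theta}\|\eta\|_{H^1(-B,B)}^2dt\le4\delta\int_{t_1}^{t_2}\|\eta\|_{H^2(-B',B')}^2dt .
\end{equation}
\end{lemma}

\noindent\emph{Proof.} Choose $\theta\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\theta(t-j)^2=1$. Set $\theta_j(t)=\theta(t/\Theta-j)$ and $J_j=[(j-1)\Theta,(j+1)\Theta]$. Suppose that $J_j\subset[t_1,t_2]$, and let $c_j=c(j\Theta)$. By \eqref{param}, $|c(t)-c_j|\le C\alpha\Theta$ on $J_j$. By \eqref{small}, $|N_x|\le C\alpha(|\eta|+|\eta_x|)$ for $|x|\le B'$. Thus \eqref{eqeta} and \eqref{param} show that $z=\theta_j\eta$ solves
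$$\partial_tz-(\cL_{c_j}z)_x-\theta_j(\dot\rho-c)\,Q_{c_j}'+\theta_j\dot c\,S_{c_j}=h,$$
where $h$ is supported in $J_j$ and
$$\|h(t)\|_{L^2(-B',B')}\le C_{B'}(\Theta^{-1}+\alpha\Theta)\|\eta(t)\|_{H^1(-B',B')} .$$
We take the Fourier transform in $t$, which preserves \eqref{ortho}, apply \eqref{lin} at each frequency $\tau$, and use Plancherel's theorem. Choosing $\Theta$ large and then $\alpha$ small, we get
$$\int\theta_j^2\,\|\eta\|_{H^1(-B,B)}^2dt\le2\delta\int_{J_j}\|\eta\|_{H^2(-B',B')}^2dt .$$
Almost every $t$ lies in two of the intervals $J_j$. If $t\in[t_1+2\Theta,t_2-2\Theta]$, both are contained in $[t_1,t_2]$. Summing over $j$ gives \eqref{loc}. \hfill$\square$

\subsection{Virial estimate for large perturbations}

Set $\kappa=\frac12\min\cI'$ and
$$e=\eta_x^2-2G+\kappa\eta^2 .$$
For a weight $\psi(t,x)$, we denote by primes the derivatives in $x$, and we put
$$\cQ[z]=\int3\psi'z_x^2+(\dot\rho\,\psi'-\psi''')z^2 .$$

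\begin{claim}\label{identity}
We have
\begin{equation}\label{id}
\frac d{dt}\int\psi e=-\cQ[\eta_x]-\kappa\cQ[\eta]+2(\dot\rho-\kappa)\int\psi Q'N+R_1+R_2+R_3,
\end{equation}
where
\begin{align*}
R_1&=\int\psi'\big(-g^2-4g\eta_{xx}+2\kappa\eta g+2(\dot\rho-\kappa)G\big)-2\int\psi''\eta_xg,\\
R_2&=2\int\psi\,\big(\eta_xm_x-gm+\kappa\eta m-\dot c\,SN\big),\qquad R_3=\int(\partial_t\psi)\,e .
\end{align*}
\end{claim}

\noindent\emph{Proof.} Note that $\partial_tG=g\,\partial_t\eta+\dot c\,SN$ and $G_x=g\eta_x+Q'N$. Let $W=\eta_{xx}+g$. We insert the three terms of $\partial_t\eta=-W_x+\dot\rho\,\eta_x+m$ into
$$\frac d{dt}\int\psi e=2\int\psi\,\big(\eta_x\partial_t\eta_x-g\,\partial_t\eta+\kappa\eta\,\partial_t\eta\big)-2\dot c\int\psi SN+R_3 .$$
The term $m$, together with $-2\dot c\int\psi SN$, gives $R_2$. The term $\dot\rho\,\eta_x$ gives
$$\dot\rho\int\psi\,(e_x+2Q'N)=-\dot\rho\int\psi'e+2\dot\rho\int\psi Q'N .$$
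The term $-W_x$ gives
$$-\int\psi'W^2-2\int(\psi'\eta_x)_xW+2\kappa\int(\psi\eta)_xW .$$
Finally,
\begin{align*}
-\int\psi'W^2-2\int(\psi'\eta_x)_xW&=\int\big(-3\psi'\eta_{xx}^2+\psi'''\eta_x^2-4\psi'g\eta_{xx}-\psi'g^2-2\psi''\eta_xg\big),\\
2\int(\psi\eta)_xW&=\int\big(-3\psi'\eta_x^2+\psi'''\eta^2+2\psi'(\eta g-G)-2\psi Q'N\big).
\end{align*}
The sum of these contributions is \eqref{id}. \hfill$\square$

\medskip

For a parameter $A\ge10$, and with $y=\sqrt{c(t)}\,x$, we now take
$$\omega=\Omega(y),\qquad \Omega(y)=\big(\cosh(y/A)\big)^{-3A/4},\qquad \psi=\int_0^y\Omega(s)^2ds .$$
Thus $\psi$ is odd and bounded, $\psi'=\sqrt c\,\omega^2$, and
\begin{equation}\label{weights}
\max\big(e^{-3|y|/4},e^{-3y^2/(8A)}\big)\le\omega\le\min\big(1,2^{3A/4}e^{-3|y|/4}\big),\qquad |\psi|\le|y|,\qquad |\psi''|\le C\psi' .
\end{equation}
Define
\begin{align*}
\cJ&=\int\psi e, & \cD&=\int\omega^2(\eta_{xx}^2+\eta_x^2+\eta^2),\\
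\cF&=\int e^{-|y|}|\eta|^p, & \cK&=\int\omega^2e^{-|y|/4}(\eta_x^2+\eta^2).
\end{align*}
The quantity $\cK$ is concentrated at a distance of order one from the soliton, whereas the weight in $\cD$ is of order one up to a distance $\sqrt A$. We have $|\cJ|\le C_A\|\eta\|_{H^1}^2$.

\begin{lemma}[Virial estimate]\label{virlemma}
There exist $\lambda,C_0>0$, independent of $A$, such that for every $A\ge10$, if $R$ is large and $\alpha$ is small depending on $A$, then
\begin{equation}\label{virial}
\frac{d\cJ}{dt}+\lambda(\cD+\cF)\le C_0\,\cK
\end{equation}
for every smooth solution with $|u|\le K$ which has an $(\alpha,R)$-crest.
\end{lemma}

\noindent\emph{Proof.} In this proof, $C$ and $\lambda$ do not depend on $A$. By \eqref{param} and \eqref{weights}, we may assume that
\begin{equation}\label{param2}
\tfrac9{10}c\le\dot\rho\le2c,\qquad |\dot c|+|\dot\rho-c|\le C\cK^{1/2}.
\end{equation}

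\smallskip

\emph{Step 1. The quadratic terms.} Let $b=-\omega'/\omega=\frac34\sqrt c\,\tanh(y/A)$, so that $b^2\le\frac9{16}c$ and $0\le b'\le\frac{3c}{4A}$. We have $(\omega^2)''=(4b^2-2b')\omega^2$. Expanding $\int\omega^2(z_x-bz)^2\ge0$, we find
$$\int\omega^2z_x^2\ge\int(b^2-b')\,\omega^2z^2 .$$
We use $\frac{11}4$ times this inequality and obtain
$$\frac1{\sqrt c}\,\cQ[z]\ge\frac14\int\omega^2z_x^2+\int\Big(\dot\rho-\frac54b^2-\frac34b'\Big)\omega^2z^2\ge\int\omega^2\Big(\frac14z_x^2+\frac c8z^2\Big),$$
since $\frac9{10}-\frac{45}{64}-\frac9{160}>\frac18$. Hence, for some $\lambda>0$,
$$\cQ[\eta_x]+\kappa\cQ[\eta]\ge2\lambda\cD .$$

\smallskip

\emph{Step 2. The force exerted by the other waves.} For $|x|\ge B_0$, we have $|\psi|\ge C^{-1}$ by \eqref{weights}. By \eqref{decay} and Claim \ref{sign}, $-\psi Q'N\ge C^{-1}e^{-|y|}|\eta|^p$ in that region. For $|x|\le B_0$ we have $|\psi Q'N|+|\eta|^p\le C\eta^2$. Since $\dot\rho-\kappa\ge\frac25c$, we obtain, after decreasing $\lambda$,
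$$2(\dot\rho-\kappa)\int\psi Q'N\le-2\lambda\cF+C\cK .$$

\smallskip

\emph{Step 3. The term $R_1$.} By Young's inequality and \eqref{gbounds},
$$|R_1|\le\frac\lambda4\cD+C\int\omega^2(g^2+|G|)\le\frac\lambda4\cD+C\cK+C\int\omega^2|\eta|^{p+1}.$$
For $|x|\le R-1$ we use $|\eta|\le C\alpha$. For $|x|\ge R-1$ we use $|\eta|\le C$ and $\omega^2\le2^{3A/2}e^{-|y|/2}e^{-|y|}$. This gives
$$\int\omega^2|\eta|^{p+1}\le C\alpha\,\cD+C\,2^{3A/2}e^{-\sqrt c\,(R-1)/2}\,\cF .$$
So $|R_1|\le\frac\lambda2(\cD+\cF)+C\cK$ if $R$ is large and $\alpha$ is small.

\smallskip

\emph{Step 4. The modulation terms.} By \eqref{decay}, \eqref{gbounds}, \eqref{param2} and $|\psi|\le|y|$,
$$|R_2|\le C\cK^{1/2}\int(1+|y|)^2e^{-|y|}(|\eta|+|\eta_x|)\le C\cK^{1/2}\Big(\int e^{-7|y|/4}(\eta^2+\eta_x^2)\Big)^{1/2}\le C\cK .$$
Next, $\partial_t\psi=\frac{\dot c}{2c}\,x\psi'$. Writing $\int x\psi'\eta_x^2=-\int(x\psi'\eta_x)_x\,\eta$ and using $|G|\le C\eta^2$, we get
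$$|R_3|\le C\cK^{1/2}\cD^{1/2}\,\|(1+|y|)\,\omega\eta\|_{L^2}.$$
We have $|\eta|\le C\alpha$ for $|x|\le R-1$ and $|\eta|\le C$ everywhere. So the last norm is at most $1$ if $R$ is large and $\alpha$ is small depending on $A$. Then $|R_3|\le\frac\lambda2\cD+C\cK$.

Inserting these four estimates in \eqref{id} gives \eqref{virial}. \hfill$\square$

\subsection{Space-time estimate -- Proof of Theorem \ref{TH2}}

\begin{proposition}\label{PROP}
There exist $A,\Theta,R,\alpha,C>0$, depending only on $f$, $K$ and $\cI$, such that the following holds. If $u$ is a solution with $|u|\le K$ which has an $(\alpha,R)$-crest on $[t_1,t_2]$, with $t_2-t_1\ge4\Theta$, then
\begin{equation}\label{spacetime}
\int_{t_1}^{t_2}(\cD+\cF)\,dt\le C\sup\big\{\|\eta(t)\|_{H^1}^2:\ t\in[t_1,t_1+2\Theta]\cup[t_2-2\Theta,t_2]\big\}.
\end{equation}
\end{proposition}

\noindent\emph{Proof.} Let $\lambda$ and $C_0$ be given by Lemma \ref{virlemma}. We choose the other constants in the following order.
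\begin{enumerate}
\item Take $B$ with $C_0e^{-\sqrt cB/4}\le\lambda/4$ for all $c\in\cI'$, and take $\delta=\lambda/(48C_0)$.
\item Let $B'$ and $\Theta$ be given by Lemmas \ref{linear} and \ref{local}.
\item Take $A\ge10$ with $A\ge cB'^2$ for all $c\in\cI'$.
\item Take $R$ large and $\alpha$ small, so that Lemmas \ref{local} and \ref{virlemma} apply.
\end{enumerate}
The first choice gives $C_0\cK\le\frac\lambda4\cD+C_0\|\eta\|_{H^1(-B,B)}^2$. By \eqref{weights}, the third one gives $\omega^2\ge\frac13$ on $[-B',B']$, so that $\|\eta\|_{H^2(-B',B')}^2\le3\cD$. Integrating \eqref{virial} and using \eqref{loc}, we obtain
$$\frac\lambda2\int_{t_1}^{t_2}(\cD+\cF)\,dt\le\cJ(t_1)-\cJ(t_2)+C_0\Big(\int_{t_1}^{t_1+2\Theta}+\int_{t_2-2\Theta}^{t_2}\Big)\|\eta\|_{H^1}^2\,dt .$$
This implies \eqref{spacetime}. \hfill$\square$

\medskip

\noindent\emph{Proof of Theorem \ref{TH2}.} Since $\eta$ is bounded in $H^1$, Proposition \ref{PROP} gives $\int_\R\cD\,dt<+\infty$. By \eqref{eqeta}, $\eta$ is Lipschitz in time with values in $H^{-2}$, hence uniformly continuous with values in $L^2$. It follows that $\eta(t)\to0$ in $L^2_{\rm loc}$ as $t\to\pm\infty$.

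The functions $c$ and $\rho-r$ are bounded, so $\{\eta(t):t\in\R\}$ is precompact in $H^1$. Therefore $\|\eta(t)\|_{H^1}\to0$ as $t\to\pm\infty$. Letting $t_1\to-\infty$ and $t_2\to+\infty$ in \eqref{spacetime}, we find $\eta\equiv0$. By \eqref{param}, $\dot c=0$ and $\dot\rho=c$, so $u$ is a soliton. \hfill$\square$

\section{Asymptotic stability -- Proof of Theorem \ref{TH1}}

We use the constants of Proposition \ref{PROP} and the decomposition of Lemma \ref{modul}. Since $\omega^2\ge e^{-3|y|/2}$, \eqref{spacetime} gives \eqref{main}. It also shows that $\cD$, $\cF$ and $\cK\le\cD$ are integrable on $[0,+\infty)$.

\medskip

\emph{Step 1. Local convergence.} As in the proof of Theorem \ref{TH2}, $\eta(t)\to0$ in $L^2_{\rm loc}$. By \eqref{param}, $|\dot c|+|\dot\rho-c|\to0$.

Let $\zeta\in C_c^\infty(\R)$, $\zeta\ge0$. For smooth solutions, Claim \ref{identity} with the weight $\zeta$ gives $|\frac d{dt}\int\zeta e|\le C_\zeta\cD$. Together with \eqref{virial}, this shows that the two functions
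$$\Lambda(t)=\cJ(t)-C_0\int_0^t\cK\,ds\qquad\text{and}\qquad\int\zeta e(t)+\frac{C_\zeta}\lambda\Lambda(t)$$
are nonincreasing. They involve only first derivatives of $\eta$, so this remains true for $H^1$ solutions. Both are bounded, hence $\int\zeta e(t)$ has a limit. This function is integrable in time, so the limit is $0$. Since $|G|\le C\eta^2$, we conclude that $\int\zeta\eta_x^2\to0$.

\medskip

\emph{Step 2. Convergence of the speed.} From \eqref{eqeta} and $\cL Q'=0$,
$$\frac d{dt}\Big(\int Q^2+2\int Q\eta\Big)=2\dot c\int S\eta-2(\dot\rho-c)\int Q'\eta+2\int Q'N .$$
The first two terms are $O(\cK)$, as in the estimate of $R_2$. By \eqref{gbounds}, the third one is $O(\cF)$ if $p=2$, and $O(\cF+\cD)$ if $p\ge4$. So the right side is integrable in time. Since $\int Q\eta\to0$ by Step 1, $M(Q_{c(t)})$ converges.

The limit points of the continuous function $c(t)$ form an interval, on which $M(Q_c)$ is constant. On this interval $E(Q_c)$ is constant too, because $\frac d{dc}E(Q_c)=-\frac c2\frac d{dc}M(Q_c)$. This proves the last part of the theorem. \hfill$\square$

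\section{Multi-soliton case}

Theorem \ref{TH1} applies to each crest separately, with the other crests regarded as part of the unknown exterior. No analysis of their interaction is needed.

\begin{theorem}[Approximate resolution implies resolution]\label{TH3}
Assume \eqref{hypf}, and let $0<\beta<\min\cI$. There exist $\alpha_1,R_1>0$, depending only on $f$, $K$, $\cI$ and $\beta$, with the following property. Let $u$ be a solution of \eqref{kdv} on $[0,+\infty)$ with $|u|\le K$. Suppose that, for some $n\ge1$ and some continuous functions $r_1,\dots,r_n$, we have for all $t\ge0$
\begin{gather*}
r_1(t)\ge\beta t+R_1,\qquad r_{j+1}(t)-r_j(t)\ge R_1,\\
\min_{c_1,\dots,c_n\in\cI}\ \sup_{x\ge\beta t}\Big|u(t,x)-\sum_{j=1}^nQ_{c_j}(x-r_j(t))\Big|\le\alpha_1 .
\end{gather*}
Then there are $C^1$ functions $c_j(t)$ and $\rho_j(t)$ such that $\rho_{j+1}-\rho_j\to+\infty$, $\dot\rho_j-c_j\to0$, and for every $\beta'>\beta$,
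\begin{equation}\label{res}
u(t)-\sum_{j=1}^nQ_{c_j(t)}(\cdot-\rho_j(t))\to0\quad\text{in }H^1(x>\beta't)\ \text{ as }t\to+\infty .
\end{equation}
If $c\mapsto M(Q_c)$ is constant on no interval, each $c_j(t)$ converges.
\end{theorem}

By translation, it is enough that the assumption hold for large $t$.

\medskip

\noindent\emph{Proof.} By \eqref{decay}, if $R_1$ is large and $\alpha_1$ is small, independently of $n$, then $u$ has an $(\alpha,R)$-crest along each $r_j$. Let $c_j,\rho_j$ be given by Theorem \ref{TH1}, and let $m_j$ and $e_j$ be the limits of $M(Q_{c_j(t)})$ and $E(Q_{c_j(t)})$.

We have $\rho_{j+1}-\rho_j\to+\infty$. Indeed, suppose that this distance stays bounded along a sequence of times. Local convergence around both crests gives $Q_{c_j}(\rho_{j+1}-\rho_j)-Q_{c_{j+1}}(0)\to0$ along that sequence. This is impossible, since $\rho_{j+1}-\rho_j\ge R_1-2$ is large.

It remains to prove \eqref{res}, for which we adapt the monotonicity argument of \cite{MMT}. From now on, constants may depend on $u$. By \eqref{small} and \eqref{param}, we may assume that $\dot\rho_j\ge\beta_1=\frac12(\beta+\min\cI)$. It suffices to treat $\beta'\in(\beta,\beta_1)$. Fix $\sigma\in(\beta,\beta')$. For a large time $t$, consider the line
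$$\ell(s)=\beta't-\sigma(t-s),\qquad 0\le s\le t,$$
and the quantities $I(s)$ and $H(s)$ associated with it in Appendix A. Since $\ell(0)=(\beta'-\sigma)t$, both $I(0)$ and $H(0)$ tend to $0$ as $t\to+\infty$.

Let $\varepsilon_0$ be as in Lemma \ref{mono}, and assume that $\alpha_1\le\varepsilon_0/2$. For some $B_1$, the set $\{|u(s)|>\varepsilon_0\}$ is contained in the union of $\{x\le\beta s\}$ and of the intervals $\{|x-\rho_j(s)|\le B_1\}$. Moreover $\ell(s)-\beta s\ge(\beta'-\sigma)t$. By Lemma \ref{mono}, the increments of $I$ and $H$ over any interval are at most the integral over that interval of
\begin{equation}\label{errors}
Ce^{-\gamma(\beta'-\sigma)t}+C\sum_{j=1}^ne^{-\gamma|\rho_j(s)-\ell(s)|}.
\end{equation}

The function $\rho_j-\ell$ increases at a rate bounded above and below. For large $t$, it vanishes at a unique time $s_j\in(0,t)$. As $t\to+\infty$, the numbers $s_j$, $t-s_j$ and $|s_j-s_k|$, $k\ne j$, all tend to $+\infty$. Fix $L>0$. Outside the intervals $[s_j-L,s_j+L]$, the integral of \eqref{errors} over $[0,t]$ is at most $Ce^{-\gamma(\beta_1-\sigma)L}+o(1)$.

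Consider one of these intervals. By Theorem \ref{TH1}, any sequence $t\to+\infty$ has a subsequence along which
$$u(s_j+s,\rho_j(s_j)+x)\to Q_c(x-cs)\quad\text{in }C([-L,L],H^1_{\rm loc}),$$
where $c$ is a limit point of $c_j$. We pass to the limit in \eqref{A1} and \eqref{A2}, integrated over $[s_j-L,s_j+L]$. The weights decay exponentially and $u$ is bounded in $H^1$, so the terms without second derivatives converge. The remaining terms are negative squares, which are weakly upper semicontinuous. Hence the upper limits of the increments of $I$ and $H$ are at most the corresponding increments for the soliton $Q_c(x-cs)$. As $L\to+\infty$, the latter tend to $m_j$ and $2e_j+m_j$, uniformly in the limit point $c$.

Adding these contributions and letting $L\to+\infty$, we obtain
\begin{equation}\label{upper}
\limsup_{t\to+\infty}I(t)\le\sum_{j=1}^nm_j,\qquad\limsup_{t\to+\infty}H(t)\le\sum_{j=1}^n(2e_j+m_j).
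\end{equation}
Let $w$ be the left side of \eqref{res}, and let $\varphi=\Phi(x-\beta't)$. The function $w$ is bounded in $H^1$ and tends to $0$ in $H^1_{\rm loc}$ around each $\rho_j$. Also $\rho_j-\beta't\to+\infty$. Therefore
$$I(t)=\sum_{j=1}^nm_j+\int\varphi w^2+o(1),\qquad H(t)=\sum_{j=1}^n(2e_j+m_j)+\int\varphi\,\big(w_x^2-2F(w)+w^2\big)+o(1).$$
By \eqref{upper}, $\int\varphi w^2\to0$. Since $|F(w)|\le Cw^2$, it follows that $\int\varphi w_x^2\to0$ as well. This proves \eqref{res}. \hfill$\square$

\appendix

\section{Monotonicity results}

Let $\gamma=\frac12\sqrt\beta$ and $\Phi(x)=\frac2\pi\arctan(e^{\gamma x})$, so that
$$0<\Phi'\le Ce^{-\gamma|x|},\qquad|\Phi'''|\le\tfrac14\beta\,\Phi' .$$
Let $\ell(s)$ be an affine function with slope $\sigma\in[\beta,\min\cI]$. With $\varphi(s,x)=\Phi(x-\ell(s))$, set
$$I(s)=\int\varphi\,u^2,\qquad H(s)=\int\varphi\,\big(u_x^2-2F(u)+u^2\big).$$
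For smooth solutions, integration by parts gives the following identities (see \cite[Appendix A]{MM}):
\begin{align}
\frac{dI}{ds}&=\int\big(-3u_x^2-\sigma u^2+2uf(u)-2F(u)\big)\varphi'+\int u^2\varphi''',\label{A1}\\
\frac{d(H-I)}{ds}&=\int\big(-(u_{xx}+f(u))^2-2u_{xx}^2-\sigma u_x^2+2f'(u)u_x^2+2\sigma F(u)\big)\varphi'+\int u_x^2\varphi'''.\label{A2}
\end{align}
For $H^1$ solutions, by approximation, \eqref{A1} holds in integrated form, and so does \eqref{A2} with $\le$ in place of the equality.

\begin{lemma}\label{mono}
There exists $\varepsilon_0>0$, depending only on $f$, $\beta$ and $\cI$, such that for every solution with $|u|\le K$ and all $s'<s''$,
$$\max\big(I(s'')-I(s'),\,H(s'')-H(s')\big)\le C\int_{s'}^{s''}\!\!\int_{|u|>\varepsilon_0}(u_x^2+u^2)\,\varphi'\,dx\,ds .$$
\end{lemma}

\noindent\emph{Proof.} We drop the terms with second derivatives and use $|\varphi'''|\le\frac14\sigma\varphi'$. Then the integrands for $I$ and for $H$ are both at most
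$$\Big(-\tfrac34\beta\,(\vartheta u_x^2+u^2)+C|u|\,(\vartheta u_x^2+u^2)\Big)\varphi',$$
with $\vartheta=0$ for $I$ and $\vartheta=1$ for $H$. Here we used $|f'(u)|\le C|u|$ and $|uf(u)|+|F(u)|\le C|u|^3$. This expression is nonpositive where $|u|\le\varepsilon_0$, if $\varepsilon_0$ is small. Elsewhere it is at most $C(u_x^2+u^2)\varphi'$. \hfill$\square$

\end{document}
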